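# Arbitrarily Small Additive Stretch for Weighted APASP in Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Yuster [JCSS'12] showed that all distances in a graph with real weights in $[0,1]$ can be estimated within an arbitrarily small constant additive error in $\widetilde O(n^{(3+\omega)/2})$ time. For undirected graphs, Chan [ESA'21] lowered the exponent to $\frac{3+\omega^2}{\omega+1}$. This is about $2.481$ under the recent bound $\omega\le\frac94$, and it is $\frac73$ even if $\omega=2$. The known conditional lower bound, from Boolean matrix multiplication, has exponent $\omega$.

We close this gap. Our first algorithm takes an undirected graph with nonnegative real weights and estimates every distance within an additive $\varepsilon W_1$ in $n^{\omega+o(1)}/\varepsilon$ time. Here $W_1$ is the weight of the heaviest edge on a shortest path between the pair. It also improves the $\widetilde O(n^{7/3})$ runtime of Cohen and Zwick [SODA'97 and JALG'01] for additive stretch $2W_1$.

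Our second algorithm has additive stretch $(2+\varepsilon)W_1$ and takes $O(n^{2.134}/\varepsilon)$ time. Its exponent is below $\omega$ whenever $\omega>2$. Both algorithms are deterministic, and neither runtime depends on the range of the weights.

We build on the multi-scale, offset-shifted $(\min,+)$-products of Saggi and Sapir [arXiv'26], with low-diameter clusters in place of their buckets. The new ingredient is to allow each cluster an error proportional to its size. Small clusters can afford high precision, and a shortest path has room for only a few large ones.

**Keywords:** approximate shortest paths, additive stretch, real weights, matrix multiplication.

## 1 Introduction

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices and nonnegative real weights, and let $\delta(u,v)$ denote distance. An algorithm for **A**ll-**P**airs **A**pproximate **S**hortest **P**aths with additive stretch $\beta$, or $+\beta$-APASP, returns for all $u,v\in V$ an estimate

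$$d[u,v]\in[\delta(u,v),\ \delta(u,v)+\beta].$$

Weights can be rescaled, so $\beta$ has to be measured against them. One convention takes weights in $[0,1]$ and a constant $\beta$. A stronger one, due to Cohen and Zwick [CZ01], takes $\beta=cW_1$, where $W_1$ is the weight of the heaviest edge on a shortest path between $u$ and $v$.

Let $\omega$ be the exponent of **F**ast **M**atrix **M**ultiplication (*FMM*). Seidel [Sei95] computes exact distances in unweighted undirected graphs in $\widetilde O(n^\omega)$ time. Shoshan and Zwick [SZ99] handle integer weights up to $M$ in $\widetilde O(Mn^\omega)$ time. Rounding real weights does not reduce to this case efficiently, because the rounding errors accumulate over as many as $n-1$ edges.

Yuster [Yus12] introduced $+\varepsilon$-APASP for bounded real weights and solved it, even for directed graphs, in $\widetilde O(n^{(3+\omega)/2})$ time for constant $\varepsilon$. Chan [Cha21] obtained $\widetilde O(n^{(3+\omega^2)/(\omega+1)})$ time for undirected graphs.

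In the other direction, any additive stretch below $2$ solves **B**oolean **M**atrix **M**ultiplication (*BMM*) [ACIM99, DHZ00]. In the unit-weight, three-layer graph of two Boolean matrices, a row and a column are at distance $2$ if their product is $1$, and at distance at least $4$ otherwise. This leaves the following question.

**Question 1.** Can $+\varepsilon$-APASP in undirected graphs with real weights in $[0,1]$ be computed in $n^{\omega+o(1)}$ time for every constant $\varepsilon>0$?

The reduction from BMM does not apply to stretch $2$ or more. Dor, Halperin and Zwick [DHZ00] compute $+2$-APASP in unweighted graphs in $\widetilde O(n^{7/3})$ time, and Cohen and Zwick [CZ01] compute $+2W_1$-APASP in weighted graphs within the same bound. FMM has since improved the unweighted bound several times. To our knowledge, it has not improved the weighted one.

**Question 2.** Assume $\omega>2$. For which constants $c$ can $+cW_1$-APASP be computed with a runtime exponent below $\omega$?

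We answer Question 1 affirmatively. Under the hypothesis that BMM requires $n^{\omega-o(1)}$ time, we also answer Question 2 for every $c\ne2$.

### 1.1 Our Results

**Theorem 1.1.** *For every $0<\varepsilon\le1$, a $+\varepsilon W_1$-APASP in an undirected graph with nonnegative real weights can be computed deterministically in $n^{\omega+o(1)}/\varepsilon$ time.*

Under the BMM hypothesis, the exponent of $+cW_1$-APASP is therefore exactly $\omega$ for every constant $0<c<2$.

Up to $n^{o(1)}$ factors, the theorem contains three earlier results for undirected graphs. For integer weights up to $M$, taking $\varepsilon=\frac1{2M}$ and rounding down gives exact distances. This recovers the bounds of Seidel and of Shoshan and Zwick. Since $W_1\le\delta(u,v)$, the theorem also recovers Zwick's multiplicative $(1+\varepsilon)$-approximation [Zwi02], in the weight-independent form of Bringmann, Künnemann and Węgrzycki [BKW19].

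**Theorem 1.2.** *For every $0<\varepsilon\le1$, a $+(2+\varepsilon)W_1$-APASP in an undirected graph with nonnegative real weights can be computed deterministically in each of the runtimes*

$$n^{2+\frac{\omega-2}{2\omega-3}+o(1)}/\varepsilon\qquad\text{and}\qquad n^{3-\frac{\sqrt3}{2}+o(1)}/\varepsilon= O(n^{2.134}/\varepsilon).$$

The first exponent is below $\omega$ if $\omega>2$. The second uses the current rectangular FMM bounds.

| Additive stretch | Previous exponent | Our exponent |
|---|---|---|
| $cW_1$, $0<c<2$ | $2.481$ [Cha21] | $\omega\le 2.25$ |
| $2W_1$ | $7/3$ [CZ01] | $\omega\le 2.25$ |
| $cW_1$, $2<c<4$ | $7/3$ [CZ01] | $2.134$ |
| $cW_1$, $4\le c<6$ | $11/5$ [RS25] | $2.134$ |

*Table 1: Runtime exponents for real weights and constant $c$, using $\omega\le\frac94$ [Ope26]. Chan's bound is stated for the heaviest edge of the whole graph in place of $W_1$.*

### 1.2 Related Results

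Exact APSP is now known to be truly subcubic [AV26], including for real weights [EZ26], but the exponents remain close to $3$. Saha and Ye [SY24] and Roditty and Sapir [RS25] use FMM in weighted graphs to combine an additive term with a multiplicative stretch of $1+\varepsilon$. The error of such an estimate grows with the distance. For unweighted graphs, $+2$-APASP was accelerated by Deng, Kirkpatrick, Rong, Vassilevska Williams and Zhong [DKRVZ22], and later by Jin, Kirkpatrick, Stawarz and Vassilevska Williams [JKSV26].

Our starting point is the multiplicative $2$-APASP algorithm of Saggi and Sapir [SS26]. At every scale it groups vertices into buckets, subtracts offsets, computes an approximate $(\min,+)$-product and restores the offsets. The cost of a bucket is linear in its size. We reuse this scheme and its cost analysis (Lemmas 2.3 and 2.7).

Shifting an exact product inside a constant-diameter cluster appears in [JKSV26]. Saha, Xu and Ye [SXY26] use low-diameter decompositions for exact multi-source distances with small integer weights. Passing up and then down through distance scales goes back to [SZ99], and sparse vertex sets that hit long paths are central to [Zwi02, Yus12, CVX21]. What we add is the allocation of precision by cluster size and the bound on the accumulated error (Lemma 4.3).

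### 1.3 Organization

Section 2 collects the tools, and Section 3 outlines the ideas. Sections 4 and 5 give the two algorithms for weights at most $1$. Section 6 extends them to arbitrary weights and completes both theorems. Section 7 lists open problems. Appendix A proves two ball-growing lemmas.

## 2 Toolkit

### 2.1 Basic Graph Notions

A graph is *normalized* if its weights lie in $[\theta,1]$ for a given $\theta>0$. In Sections 2–5, $H=(V,E,w)$ is a normalized undirected graph with $n\ge2$ vertices, $\delta$ is its distance function, and $0<\varepsilon\le1$.

For a path $P$, let $w(P)$ be its weight, $W_1(P)$ the weight of its heaviest edge, and $P[x,y]$ its subpath from $x$ to $y$. The *position* of a vertex on $P$ is the weight of the prefix ending at that vertex. Let $ball(v,r)=\{x\mid\delta(v,x)\le r\}$. Our bounds involving $W_1$ hold for every shortest path between the pair.

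A table $d$ is *valid* if $d[u,v]\ge\delta(u,v)$ for all $u,v$. The *initial table* has $0$ on the diagonal, $w(u,v)$ on edges and $\infty$ elsewhere. To *update* an entry with a value is to replace it by the smaller of the two, so entries never increase. Tables need not be symmetric. We write $d[X,Y]$ for the submatrix with rows $X$ and columns $Y$.

We work on a real RAM with unit-cost arithmetic, floor and binary logarithm. The notation $\widetilde O$ hides factors polylogarithmic in $n$, $1/\varepsilon$ and $1/\theta$. An $o(1)$ in an exponent stands for an arbitrarily small fixed positive constant.

### 2.2 Hierarchy of Terminals and Clusters

Let $h=\lceil\log_2n\rceil$ and $\lambda=h+1$. The next two lemmas are standard consequences of ball growing, and the second is a sparse cover in the sense of Awerbuch and Peleg [AP90, ABCP98]. Appendix A proves the versions we need.

**Lemma 2.1.** *In $\widetilde O(n^2)$ time we can compute sets $V=R_0\supseteq R_1\supseteq\dots\supseteq R_h$ with $|R_\ell|\le8\lambda n/2^\ell$ and the following property. For every shortest path $P$, every closed interval of length $2^\ell$ inside $[0,w(P)]$ contains the position of a vertex of $R_\ell$ on $P$.*

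**Lemma 2.2.** *Given $r>0$, in $\widetilde O(n^2)$ time we can compute a family of vertex sets, called clusters, such that:*

1. *every vertex $v$ is assigned a home cluster that contains $ball(v,r)$;*
2. *any two vertices of a cluster are at distance at most $8\lambda r$ in $H$;*
3. *every vertex belongs to at most $\lambda$ clusters.*

For each *level* $\ell\in\{0,\dots,h\}$, let $\mathcal C_\ell$ be the family given by Lemma 2.2 for $r=3\cdot2^\ell$. Distances inside its clusters are at most

$$\Delta_\ell=24\lambda\cdot2^\ell.$$

Set $R_{-1}=V$. The *terminals* of $Q\in\mathcal C_\ell$ are $T_Q=Q\cap R_{\ell-1}$. Clusters without terminals are ignored. The two lemmas give

$$\sum_{Q\in\mathcal C_\ell}|T_Q|\le\frac{16\lambda^2n}{2^\ell}.\tag{1}$$

Given an integer threshold $\sigma\in[1,n]$, a cluster is *small* if $|T_Q|\le\sigma$ and *large* otherwise. Let $Z$ be the union of $T_Q$ over the large clusters of all levels. For $\sigma=n$, every cluster is small and $Z=\varnothing$.

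### 2.3 Matrix Multiplications

The $(\min,+)$-product is $(A\star B)[i,j]=\min_k\{A[i,k]+B[k,j]\}$. Let $MM(p,q,r)$ be the time needed for the ordinary product of a $p\times q$ and a $q\times r$ integer matrix. Let $\omega(a,b,c)$ be the exponent of $MM(n^a,n^b,n^c)$. It is symmetric in its arguments and homogeneous of degree one. Define

$$\rho(\sigma)=\max_{1\le g\le\sigma}\frac{MM(g,g,n)}{g}.$$

**Lemma 2.3** (following [SS26]). *Fix $\gamma\in(0,1]$. If $\sigma\le n^\gamma$, then $\rho(\sigma)\le n^{\omega(\gamma,\gamma,1)-\gamma+o(1)}$.*

*Proof.* Let $\mu=\omega(\gamma,\gamma,1)$, so $\mu\ge1+\gamma$, and fix $\zeta>0$. For $g\le\sigma$, put $N=g^{1/\gamma}\le n$ and divide the $n$ columns into $O(n/N)$ blocks of width $\lceil N\rceil$. Then

$$MM(g,g,n)=O\!\left(\tfrac nN\cdot N^{\mu+\zeta}\right)=O\!\left(gn\cdot N^{\mu-1-\gamma+\zeta}\right)=O\!\left(g\cdot n^{\mu-\gamma+\zeta}\right).\qquad\square$$

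The following bounds are needed only for numerical exponents.

**Theorem 2.4** ([Ope26, Uzn26, ABZ26]). *We have $\omega\le\frac94$, and $\omega(1,k,1)\le1+k+\frac1{4k}$ for every $k\ge\frac12$.*

### 2.4 Useful Approximations

**Theorem 2.5** ([AGM97]). *The $(\min,+)$-product of a $p\times q$ and a $q\times r$ matrix with entries in $\{0,\dots,M\}$ can be computed in $\widetilde O(M\cdot MM(p,q,r))$ time.*

**Theorem 2.6** ([Zwi02]). *Given a directed graph with $g$ vertices and real weights in $[1,M]$, and $0<\xi\le1$, one can deterministically compute estimates of all distances, each between the distance and $1+\xi$ times the distance. The runtime is $g^{\omega+o(1)}\xi^{-1}\operatorname{polylog}(M/\xi)$.*

The next lemma is our form of the offset-shifted product of [SS26]. Its truncation step is as in [JKSV26].

**Lemma 2.7.** *Let $A$ be a $p\times q$ matrix with entries in $[0,\Delta]$, let $B$ be a $q\times n$ matrix with entries in $\mathbb R\cup\{\infty\}$, and let $0<\eta\le\Delta$. In $\widetilde O(\frac\Delta\eta\cdot MM(p,q,n))$ time we can compute a matrix $C=\mathrm{Offset\_Product}(A,B,\eta)$ with $A\star B\le C\le A\star B+\eta$ entrywise.*

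*Proof.* Let $o_v=\min_kB[k,v]$. If $o_v=\infty$, then column $v$ of the product is infinite, and we set it aside. For the other columns put $\bar B[k,v]=\min\{B[k,v]-o_v,\Delta\}$.

An index attaining $o_v$ shows that $(A\star B)[i,v]-o_v\le\Delta$. Every term that uses a truncated entry is still at least $\Delta$. Hence $(A\star\bar B)[i,v]=(A\star B)[i,v]-o_v$.

Round $A$ and $\bar B$ up to multiples of $\eta/2$, multiply them by Theorem 2.5, and add $o_v$ back to column $v$. The rounding adds at most $\eta$. $\square$

## 3 Overview

### 3.1 Offsets Over Multiple Scales

Suppose we know good estimates between the terminals of a level-$\ell$ cluster. Lemma 2.7 then passes estimates for a target $v$ from one terminal to another. Its cost depends on the diameter of the cluster, which is $\widetilde O(2^\ell)$, however far away $v$ is. By (1), the level has only $\widetilde O(n/2^\ell)$ terminals, and the two factors cancel.

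Every shortest path splits into $O(\log n)$ segments whose levels first rise and then fall. One sweep up and down the levels therefore yields all distances, and each step of the sweep may lose $\varepsilon/O(\log n)$.

### 3.2 Precision Proportional to Size

The difficulty lies in obtaining the estimates between terminals. They are built from lower levels, so a single estimate may inherit the errors of $\Omega(n)$ short pieces. Computing every piece with precision $\varepsilon/n$ would cost about $n^{\omega+1}/\varepsilon$.

Instead, a cluster with $g$ terminals works with precision about $\varepsilon g/n$. By Theorem 2.6 this costs about $ng^{\omega-1}/\varepsilon$, and these costs sum to about $n^\omega/\varepsilon$.

A cluster has small diameter, so a *shortest* path has only $O(\log n)$ pieces in it. The error along the path is thus controlled by the total size of all clusters, which is bounded by (1).

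### 3.3 Going Below $\omega$

With additive stretch $2W_1$, a path through a dense part of the graph may detour through a small hitting set $S$. In a large cluster we then skip the local computation and compute the terminals' rows directly, by an offset product with inner dimension $|S|$. The sweep carries these rows to the other vertices. Every matrix product now has two dimensions well below $n$, or splits into such products.

## 4 $+\varepsilon$-APASP in $n^{\omega+o(1)}$ Time

Algorithm 1 has a size threshold $\sigma$ and a length bound $L\ge1$, both of which are needed in Section 5. For Theorem 1.1 it suffices to take $\sigma=L=n$.

> **Algorithm 1:** Propagate$(H,d,\sigma,L,\varepsilon)$
>
> **Input:** A normalized graph with its hierarchy, and a valid table $d$ that is entrywise at most the initial table.
>
> 1. Set $\eta\gets\frac{\varepsilon}{4\lambda}$ and $\xi\gets\frac{\eta}{2500\lambda^4}$.
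> 2. *Local phase.* For $\ell=0,1,\dots,h$ and each small $Q\in\mathcal C_\ell$:
>    - Set $\xi_Q\gets\xi\cdot\max\{|T_Q|/n,\ 1/L\}$.
>    - Let $K_Q$ be the complete directed graph on $T_Q$ with weights $\min\{d[a,b],\Delta_\ell\}$.
>    - Update $d[T_Q,T_Q]$ with $(1+\xi_Q)$-approximate distances in $K_Q$ (Theorem 2.6).
> 3. *Sweep.* For $\ell=0,1,\dots,h-1,h,h-1,\dots,0$ and each small $Q\in\mathcal C_\ell$:
>    - Let $A[a,b]\gets\min\{d[a,b],\Delta_\ell\}$ for $a,b\in T_Q$.
>    - Update $d[T_Q,V]$ with Offset_Product$(A,d[T_Q,V],\eta)$.

### 4.1 Proof of Approximation

We begin with the lower bound on the estimates.

**Lemma 4.1.** *The table stays valid throughout Algorithm 1.*

*Proof.* For $a,b\in T_Q$ with $Q\in\mathcal C_\ell$ we have $\delta(a,b)\le\Delta_\ell$. So if $d$ is valid, then $\min\{d[a,b],\Delta_\ell\}\ge\delta(a,b)$. By the triangle inequality, neither a distance in $K_Q$ nor an entry of $A\star d[T_Q,V]$ is smaller than the corresponding distance in $H$. Theorem 2.6 and Lemma 2.7 never underestimate these quantities. $\square$

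An *$\ell$-segment* is an oriented shortest path with at least one edge, with both endpoints in $R_\ell$, and with weight at most $3\cdot2^\ell$. Its *home* is the level-$\ell$ home cluster of its first vertex. The home contains the whole segment, and both endpoints are terminals of the home. If the first vertex is not in $Z$, then the home is small.

**Lemma 4.2.** *For $\ell\ge1$, every $\ell$-segment is either an $(\ell-1)$-segment or a concatenation of $(\ell-1)$-segments of weight at least $2^{\ell-1}$ each.*

*Proof.* Let $r=2^{\ell-1}$. While the remaining path has weight more than $3r$, cut it at a vertex of $R_{\ell-1}$ whose position on it lies in $[r,2r]$. Such a vertex exists by Lemma 2.1. The part removed has weight in $[r,2r]$, and the part left has weight more than $r$. $\square$

The next lemma is the core of the analysis.

**Lemma 4.3.** *Let $P$ be an $\ell$-segment from $a$ to $b$ with $w(P)\le L$, such that no vertex of $P$ other than $b$ is in $Z$. After the local phase, $d[a,b]\le w(P)+\eta$.*

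*Proof.* Start with $\mathcal P_\ell=\{P\}$ and apply Lemma 4.2 repeatedly. This gives partitions $\mathcal P_\ell,\mathcal P_{\ell-1},\dots,\mathcal P_0$ of $P$, each refining the previous one, where $\mathcal P_j$ consists of $j$-segments. We call these segments *pieces*. By downward induction, either $\mathcal P_j$ has a single piece or all its pieces have weight at least $2^j$.

Let $Q(\pi)$ be the home of a piece $\pi\in\mathcal P_j$. The first vertex of $\pi$ is not $b$, so $Q(\pi)$ is small and the local phase processes it.

**Few pieces share a home.** Consider the pieces of $\mathcal P_j$ with a given home $Q$. Their first vertices are at least $2^j$ apart along $P$. They lie in $Q$ and $P$ is a shortest path, so they are also at most $\Delta_j$ apart along $P$. Hence there are at most $24\lambda+1\le25\lambda$ such pieces.

Using $w(\pi)\le3\cdot2^j$, $w(P)\le L$ and (1), we obtain

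$$\begin{aligned}
\sum_{\pi\in\mathcal P_j}\xi_{Q(\pi)}\,w(\pi)
&\le\xi\sum_{\pi\in\mathcal P_j}\left(\frac{|T_{Q(\pi)}|}{n}+\frac1L\right)w(\pi)\\
&\le\xi\left(3\cdot2^j\cdot25\lambda\cdot\frac{16\lambda^2}{2^j}+1\right)\le1201\lambda^3\xi.
\end{aligned}\tag{2}$$

**The errors accumulate slowly.** For $\pi\in\mathcal P_j$, let $D_j(\pi)$ be the entry of $d$ for its endpoints just after level $j$ of the local phase. Define

$$e_j=\sum_{\pi\in\mathcal P_j}D_j(\pi)-w(P),\qquad e_{-1}=0.$$

For $j=0$, let $s(\pi)=w(\pi)$. For $j\ge1$, let $s(\pi)$ be the sum of $D_{j-1}(\pi')$ over the pieces $\pi'\in\mathcal P_{j-1}$ inside $\pi$. By validity, $s(\pi)\ge w(\pi)$. Moreover, $\sum_{\pi\in\mathcal P_j}(s(\pi)-w(\pi))=e_{j-1}$.

The graph $K_{Q(\pi)}$ contains a path of weight at most $s(\pi)$ between the endpoints of $\pi$. For $j=0$, every vertex of $\pi$ is a terminal, and we follow the edges of $\pi$. For $j\ge1$, the endpoints of the pieces $\pi'$ lie in $Q(\pi)\cap R_{j-1}=T_{Q(\pi)}$, and we follow these endpoints.

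Hence $D_j(\pi)\le(1+\xi_{Q(\pi)})\,s(\pi)$. Since $\xi_{Q(\pi)}\le\xi$,

$$D_j(\pi)-w(\pi)\le(1+\xi)\bigl(s(\pi)-w(\pi)\bigr)+\xi_{Q(\pi)}\,w(\pi).$$

Summing over $\mathcal P_j$ and applying (2) gives $e_j\le(1+\xi)e_{j-1}+1201\lambda^3\xi$. There are at most $\lambda$ levels, and $(1+\xi)^\lambda\le2$. Therefore $e_\ell\le2402\lambda^4\xi\le\eta$. $\square$

**Lemma 4.4.** *Let $d_0$ be the input table of Algorithm 1. Let $P$ be a shortest path from $u$ to $y$ with $w(P)\le L$, such that no vertex of $P$ other than $y$ is in $Z$. Then, for every $v\in V$, the output satisfies*

$$d[u,v]\le\delta(u,y)+d_0[y,v]+\varepsilon.$$

*Proof.* Let $k$ be the highest level such that $P$ meets $R_k$. For $\ell\le k$, let $a_\ell$ and $b_\ell$ be the first and last vertices of $R_\ell$ on $P$. The vertices

$$u=a_0,\ a_1,\ \dots,\ a_k,\ b_k,\ \dots,\ b_1,\ b_0=y$$

appear on $P$ in this order, possibly with repetitions.

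For $\ell<k$, Lemma 2.1 places $a_{\ell+1}$ within distance $2^{\ell+1}$ of $u$, and $b_{\ell+1}$ within distance $2^{\ell+1}$ of $y$. (If $w(P)<2^{\ell+1}$, this is immediate.) So each of $P[a_\ell,a_{\ell+1}]$ and $P[b_{\ell+1},b_\ell]$ is an $\ell$-segment or a single vertex.

If $k<h$, then $P$ avoids $R_{k+1}$, so $w(P)<2^{k+1}$. If $k=h$, then $w(P)<n\le2^k$. In both cases $P[a_k,b_k]$ is a $k$-segment or a single vertex.

Read from $y$ back to $u$, these subpaths have levels $0,1,\dots,k,\dots,1,0$. This is a subsequence of the levels in the sweep, so we can match each subpath to a step of the sweep, in order.

Consider a matched segment from $a$ to $b$. Its home $Q$ is small and $a,b\in T_Q$. By Lemma 4.3, $A[a,b]\le\delta(a,b)+\eta$ when the sweep processes $Q$. By Lemma 2.7, the step ends with

$$d[a,v]\le\delta(a,b)+d_{\mathrm{old}}[b,v]+2\eta,$$

where $d_{\mathrm{old}}$ is the table before the step. Chaining these inequalities over at most $2\lambda$ segments gives a total error of at most $4\lambda\eta=\varepsilon$. $\square$

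### 4.2 Running Time

**Lemma 4.5.** *Including the construction of the hierarchy, Algorithm 1 runs in time*

$$\widetilde O\left(\frac{n^{o(1)}}{\varepsilon}\cdot\Bigl(\min\{n^2\sigma^{\omega-2},\ Ln\sigma^{\omega-1}\}+n\rho(\sigma)\Bigr)\right).$$

*Proof.* The hierarchy takes $\widetilde O(n^2)$ time, which is covered because $\rho(\sigma)\ge n$.

In the local phase, the weights of $K_Q$ lie in $[\theta,\Delta_\ell]$. By Theorem 2.6, a cluster with $g\le\sigma$ terminals costs, up to the factor $\widetilde O(n^{o(1)}/\varepsilon)$,

$$g^\omega\cdot\min\{n/g,\ L\}\le g\cdot\min\{n\sigma^{\omega-2},\ L\sigma^{\omega-1}\}.$$

By (1), the values of $g$ sum to $\widetilde O(n)$ over all levels.

In the sweep, a level-$\ell$ cluster with $g\le\sigma$ terminals costs $\widetilde O(2^\ell g\rho(\sigma)/\varepsilon)$ by Lemma 2.7. By (1), each of the $2h+1$ steps costs $\widetilde O(n\rho(\sigma)/\varepsilon)$. $\square$

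**Corollary 4.6.** *In a normalized graph, a $+\varepsilon$-APASP can be computed deterministically in $\widetilde O(n^{\omega+o(1)}/\varepsilon)$ time.*

*Proof.* Run Algorithm 1 on the initial table with $\sigma=L=n$. Then $Z=\varnothing$, and every shortest path has weight at most $L$. Lemma 4.1 and Lemma 4.4 with $y=v$ give $\delta(u,v)\le d[u,v]\le\delta(u,v)+\varepsilon$. Lemma 2.3 with $\gamma=1$ gives $\rho(n)\le n^{\omega-1+o(1)}$, and the runtime follows from Lemma 4.5. $\square$

## 5 $+(2W_1+\varepsilon)$-APASP Faster Than $n^\omega$

For $S\subseteq V$, let $\delta_S(u,v)=\min_{s\in S}\{\delta(u,s)+\delta(s,v)\}$. Our main subroutine computes valid estimates that exceed $\delta_S$ by at most $\varepsilon$.

> **Algorithm 2:** Through_Set$(H,S,\sigma,L,\varepsilon)$
>
> **Input:** A normalized graph, a set $S$ with $|S|\le\sigma\le n$, and $L=2^k$ for an integer $0\le k\le h$.
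>
> 1. Build the hierarchy of $H$, and let $d$ be the initial table.
> 2. For each $y\in S\cup R_k$, set $d[y,\cdot]\gets\delta(y,\cdot)$ using Dijkstra's algorithm.
> 3. For each level $\ell$ and each large $Q\in\mathcal C_\ell$:
>    - Pick $z\in T_Q$ and let $S_Q=\{s\in S\mid\delta(z,s)<\infty\}$. Skip $Q$ if $S_Q=\varnothing$.
>    - Set $A[a,s]\gets\delta(a,s)-\delta(z,s)+\Delta_\ell$ for $a\in T_Q$ and $s\in S_Q$.
>    - Set $B[s,v]\gets\delta(z,s)+\delta(s,v)-\Delta_\ell$ for $s\in S_Q$ and $v\in V$.
>    - Update $d[T_Q,V]$ with Offset_Product$(A,B,\varepsilon/2)$.
> 4. Run Propagate$(H,d,\sigma,L,\varepsilon/2)$ and return $d$.

We apply this subroutine inside the framework of [DHZ00, CZ01], using doubling degree classes as in [DKRVZ22].

Fix an order of the edges by weight. For an integer $t\ge1$, let $E_t$ contain the $t$ lightest edges at each vertex. Then $|E_t|\le nt$, the sets $E_t$ grow with $t$, and $E_t=E$ for $t\ge n$.

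Let $S_t$ contain, for every vertex of degree more than $t$, the other endpoint of one of its $t$ lightest edges. The greedy hitting set algorithm finds such a set of size $O(n\log n/t)$ in $\widetilde O(n^2)$ time [ACIM99]. The definitions give the following.

**Observation 5.1.** *If $(x,y)\in E\setminus E_t$, then there is $s\in S_t$ with $(y,s)\in E_t$ and $w(y,s)\le w(x,y)$.*

> **Algorithm 3:** Additive_APASP$(H,\tau,\varepsilon)$, for a constant $0<\tau<\frac12$
>
> 1. Set $q\gets\lceil n^\tau\rceil$, and let $d$ be the initial table.
> 2. Run Dijkstra's algorithm in $(V,E_{q^2})$ from each $s\in S_q$. Update $d[s,\cdot]$ and $d[\cdot,s]$.
> 3. For each $u\in V$, run Dijkstra's algorithm from $u$ in $(V,E_q)$, augmented by an edge $(u,s)$ of weight $d[u,s]$ for every $s\in S_q$. Update $d[u,\cdot]$.
> 4. For each $t\in\{q^2,2q^2,4q^2,\dots\}$ with $t<n$:
>    - Set $\sigma\gets\lfloor n/t\rfloor$, and let $L$ be the largest power of two not exceeding $t/q$.
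>    - Divide $S_t$ into $O(\log n)$ parts of size at most $\sigma$.
>    - For each part $S$, update $d$ with Through_Set$((V,E_{2t}),S,\sigma,L,\varepsilon)$.
> 5. Return $d$.

### 5.1 Proof of Approximation

**Lemma 5.2.** *Algorithm 2 returns a valid table with $d[u,v]\le\delta_S(u,v)+\varepsilon$ for all $u,v\in V$.*

*Proof.* In Step 3, $|\delta(a,s)-\delta(z,s)|\le\delta(a,z)\le\Delta_\ell$. So the entries of $A$ lie in $[0,2\Delta_\ell]$, and Lemma 2.7 applies. The shifts in $A$ and $B$ cancel, and vertices of $S\setminus S_Q$ are unreachable from $T_Q$. Hence $A\star B$ equals $\delta_S$ on $T_Q\times V$. Since $\delta_S\ge\delta$, the table $d_0$ after Step 3 is valid. By Lemma 4.1, so is the output.

Suppose $\delta_S(u,v)$ is finite and attained by $s\in S$. Let $P$ be a shortest path from $u$ to $s$, and let $y$ be its first vertex in $Z\cup S\cup R_k$. By Lemma 2.1, $\delta(u,y)\le L$.

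If $y\in S\cup R_k$, then $d_0[y,v]=\delta(y,v)$. If $y\in Z$, then $d_0[y,v]\le\delta_S(y,v)+\varepsilon/2$. In either case,

$$d_0[y,v]\le\delta(y,s)+\delta(s,v)+\varepsilon/2.$$

No vertex of $P$ before $y$ is in $Z$, so Lemma 4.4 applies to $P[u,y]$. It gives

$$d[u,v]\le\delta(u,y)+\delta(y,s)+\delta(s,v)+\varepsilon=\delta_S(u,v)+\varepsilon.\qquad\square$$

**Lemma 5.3.** *Algorithm 3 returns a valid table with $d[u,v]\le w(P)+2W_1(P)+\varepsilon$ for every path $P$ from $u$ to $v$ in $H$.*

*Proof.* Distances in subgraphs are at least the distances in $H$. Validity therefore follows from the triangle inequality and Lemma 5.2. For the upper bound there are three cases.

1. **$P\subseteq E_q$.** Step 3 gives $d[u,v]\le w(P)$.

2. **$P\subseteq E_{q^2}$ and $P\not\subseteq E_q$.** Let $(x,y)$ be the last edge of $P$ outside $E_q$, with $y$ after $x$. Take $s\in S_q$ from Observation 5.1. Step 2 gives $d[u,s]\le w(P[u,y])+w(y,s)$. Step 3 can use the added edge $(u,s)$, then $(s,y)$, and then $P[y,v]$. Thus $d[u,v]\le w(P)+2w(y,s)\le w(P)+2W_1(P)$.

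3. **$P\not\subseteq E_{q^2}$.** Let $t$ be the largest value in Step 4 with $P\not\subseteq E_t$. Then $P\subseteq E_{2t}$. Apply Observation 5.1 to an edge $(x,y)$ of $P$ outside $E_t$ to obtain $s\in S_t$. The graph $(V,E_{2t})$ contains both $P$ and $(y,s)$. It therefore has a walk from $u$ to $v$ through $s$ of weight at most $w(P)+2W_1(P)$. Apply Lemma 5.2 to the part of $S_t$ that contains $s$. $\square$

### 5.2 Running Time

**Lemma 5.4.** *On a graph with $m$ edges, Algorithm 2 runs in time*

$$\widetilde O\left(\Bigl(\sigma+\frac nL\Bigr)(m+n)+\frac{n^{o(1)}}\varepsilon\bigl(Ln\sigma^{\omega-1}+n\rho(\sigma)\bigr)\right).$$

*Proof.* The first term pays for Step 2, since $|R_k|=\widetilde O(n/L)$. For a large cluster with $g>\sigma$ terminals,

$$MM(g,\sigma,n)\le\lceil g/\sigma\rceil\cdot MM(\sigma,\sigma,n)\le2g\rho(\sigma).$$

By Lemma 2.7 and (1), Step 3 takes $\widetilde O(n\rho(\sigma)/\varepsilon)$ time. Lemma 4.5 bounds Steps 1 and 4. $\square$

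**Lemma 5.5.** *Let $\gamma=1-2\tau$. Algorithm 3 runs in $\widetilde O(n^{\kappa+o(1)}/\varepsilon)$ time, where*

$$\kappa=\max\bigl\{2+\tau,\ \ 2-\tau+\gamma(\omega-2),\ \ 1-\gamma+\omega(\gamma,\gamma,1)\bigr\}.$$

*For $\omega>2$, a suitable $\tau$ gives $\kappa\le2+\frac{\omega-2}{2\omega-3}$. Under Theorem 2.4, a suitable $\tau$ gives $\kappa\le3-\frac{\sqrt3}2$.*

*Proof.* Step 2 runs $\widetilde O(n/q)$ searches over $nq^2$ edges, and Step 3 runs $n$ searches over $O(nq)$ edges. Each step takes $\widetilde O(n^2q)=\widetilde O(n^{2+\tau})$ time.

Step 4 makes $O(\log^2n)$ calls to Algorithm 2. In each call, $m\le2nt$, $\sigma\le n/t\le n^\gamma$ and $L=\Theta(t/q)$. We bound the three terms of Lemma 5.4 in turn.

- The searches cost $(\sigma+n/L)(m+n)=O(n^2q)$.
- The local phase has $Ln\sigma^{\omega-1}\le n^2(n/t)^{\omega-2}/q\le n^{2-\tau+\gamma(\omega-2)}$.
- Lemma 2.3 gives $n\rho(\sigma)\le n^{1-\gamma+\omega(\gamma,\gamma,1)+o(1)}$.

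This proves the formula for $\kappa$.

Splitting into square blocks gives $\omega(\gamma,\gamma,1)\le1-\gamma+\gamma\omega$. The last two terms of $\kappa$ are then at most $2+\gamma(\omega-2)$. For $\tau=\frac{\omega-2}{2\omega-3}$ we have $\gamma(\omega-2)=\tau$, which proves the first bound.

Theorem 2.4 gives

$$\omega(\gamma,\gamma,1)=\gamma\cdot\omega(1,1/\gamma,1)\le1+\gamma+\gamma^2/4.$$

Take $\tau=1-\frac{\sqrt3}2$, so that $\gamma=\sqrt3-1$ and $\gamma^2/4=\tau$. The first and third terms of $\kappa$ are at most $2+\tau$. The second is at most $2-\tau+\gamma/4<2.05$. $\square$

## 6 Arbitrary Real Weights

We now replace the global unit of weight by $W_1$. Contracting light edges to avoid a dependence on the weight range is a known device, used for multiplicative APASP in [BKW19].

**Lemma 6.1.** *Let $c\ge0$ and $\kappa\ge2$ be constants. Suppose that for every normalized graph on $N$ vertices we can compute, in $\widetilde O(N^\kappa/\varepsilon)$ time, a valid table with $d[u,v]\le w(P)+cW_1(P)+\varepsilon$ for every path $P$ from $u$ to $v$. Then $+(c+\varepsilon)W_1$-APASP in undirected graphs with nonnegative real weights can be computed in $n^\kappa\varepsilon^{-1}\operatorname{polylog}n$ time.*

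*Proof.* If $\varepsilon<1/n$, the Floyd–Warshall algorithm is fast enough. Otherwise set $\theta=\frac\varepsilon{4n}$, so that all hidden factors are polylogarithmic in $n$.

Compute a minimum spanning forest $F$ of $G$. Let $b(u,v)$ be the largest weight on the path from $u$ to $v$ in $F$. All these values can be found in $O(n^2)$ time. Disconnected pairs have distance $\infty$, and pairs with $b(u,v)=0$ have distance $0$. For any other pair, every shortest path $P$ satisfies

$$b(u,v)\le W_1(P)\le\delta(u,v)\le n\cdot b(u,v).\tag{3}$$

**The scales.** For each $M=2^j$ with $j\in\mathbb Z$, define a graph $H_M$ as follows. Delete the edges heavier than $M$ and contract the edges lighter than $\theta M$. Remove loops and isolated vertices, keep only the lightest of any parallel edges, and divide all weights by $M$. The result is normalized. Let $\bar u$ denote the image of $u$.

The edges of $F$ with weights in $[\theta M,M]$ form a spanning forest of $H_M$. Hence the number $N_M$ of vertices of $H_M$ is at most twice the number of these edges. Each edge has its weight in $[\theta M,M]$ for $O(\log n)$ values of $M$. It follows that $\sum_MN_M=O(n\log n)$.

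There are thus $O(n\log n)$ nonempty graphs $H_M$. After sorting the edges, each is built in $\widetilde O(n)$ time plus time near-linear in the number of edges with weights in $[\theta M,M]$. This is $\widetilde O(n^2)$ in total.

Run the assumed algorithm on each nonempty $H_M$ with error $\varepsilon/4$, obtaining a table $d_M$. Since $N_M\le n$, the total time is $\sum_M\widetilde O(N_M^\kappa/\varepsilon)=\widetilde O(n^\kappa/\varepsilon)$.

**The estimates.** For a pair with $b=b(u,v)>0$, output

$$d[u,v]=\min_{M=2^j\in[b,\,2nb]}\bigl\{M\cdot d_M[\bar u,\bar v]+n\theta M\bigr\}.$$

Each of these $O(\log n)$ scales satisfies $\theta M<b\le M$. So $\bar u$ and $\bar v$ are distinct, connected vertices of $H_M$.

A simple path in $H_M$ expands to a path in $G$ by adding fewer than $n$ contracted edges, each lighter than $\theta M$. Hence $d[u,v]\ge\delta(u,v)$.

For the upper bound, let $P$ be any shortest path from $u$ to $v$, and choose $M$ with $W_1(P)\le M<2W_1(P)$. By (3), this scale appears in the minimum. The image of $P$ contains a path $P'$ from $\bar u$ to $\bar v$ with $M\cdot w(P')\le w(P)$ and $M\cdot W_1(P')\le W_1(P)$. Therefore

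$$d[u,v]\le w(P)+cW_1(P)+\frac{\varepsilon M}4+\frac{\varepsilon M}4\le\delta(u,v)+(c+\varepsilon)W_1(P).\qquad\square$$

*Proof of Theorem 1.1.* Apply Lemma 6.1 with $c=0$ to Corollary 4.6. $\square$

*Proof of Theorem 1.2.* If $\omega=2$, Theorem 1.1 already suffices. Otherwise, apply Lemma 6.1 with $c=2$ to Lemmas 5.3 and 5.5. $\square$

## 7 Conclusion and Open Problems

In undirected graphs, real weights cost no more than unit weights once an additive error of $\varepsilon W_1$ is allowed, for any constant $\varepsilon>0$. Assume that $\omega>2$ and that BMM requires $n^{\omega-o(1)}$ time. Then the exponent of $+cW_1$-APASP equals $\omega$ for $0<c<2$ and is smaller than $\omega$ for $c>2$.

At $c=2$ we lower the exponent from $\frac73$ to $\omega$, but we do not determine it.

**Question 3.** If $\omega>2$, can $+2W_1$-APASP with real weights be computed with an exponent below $\omega$?

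Our use of clusters relies on the symmetry of distances, and Yuster's directed bound is unaffected by our results.

**Question 4.** Can $+\varepsilon$-APASP in directed graphs with real weights in $[0,1]$ be computed as fast as exact APSP in unweighted directed graphs?

## Appendix A: Ball Growing

Both constructions grow balls in a residual graph $H'$, from which vertices are deleted over time. With an adjacency matrix, Dijkstra's algorithm finds a ball of $g$ vertices in $O(gn)$ time.

*Proof of Lemma 2.1.* We construct a set $R'_\ell$ for each level and put $R_\ell=\bigcup_{j\ge\ell}R'_j$. It suffices that $R'_\ell$ has the interval property and that $|R'_\ell|\le4\lambda n/2^\ell$.

If $2^\ell<4\lambda$, take $R'_\ell=V$. The interval property holds because every edge weighs at most $1$.

Otherwise let $k=2^\ell/(4\lambda)\ge1$, and start with $H'=H$. While $H'$ is nonempty, pick a vertex $z$ of $H'$ and let $B_i$ be its ball of radius $i$ in $H'$. Find the least integer $i\ge0$ with

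$$|B_{i+1}|\le(1+1/k)\,|B_i|.$$

Since $(1+1/k)^k\ge2$, we have $i\le k\log_2n<k\lambda$. Call $B_i$ a *region*, add $B_{i+1}\setminus B_i$ to $R'_\ell$, and delete $B_{i+1}$ from $H'$. The regions are disjoint, so $|R'_\ell|\le n/k$. The construction takes $O(n^2)$ time.

Every neighbor of $B_i$ in $H'$ lies in $B_{i+1}$, so no edge joins two regions. A shortest path that avoids $R'_\ell$ therefore stays inside one region, and its weight is less than $2k\lambda=2^{\ell-1}$.

Now take a shortest path $P$ and a closed interval of length $2^\ell$ inside $[0,w(P)]$. The vertices with positions in this interval form a subpath of weight at least $2^\ell-2\ge2^{\ell-1}$. This subpath must meet $R'_\ell$. $\square$

*Proof of Lemma 2.2.* We proceed in phases. A phase starts with $H'=H$ and with $U$ equal to the set of vertices that have no home yet.

While $U\ne\varnothing$, pick $z\in U$ and let $B_i$ be its ball of radius $ir$ in $H'$. Find the least even $i\ge0$ with

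$$|B_{i+2}|\le2|B_i|\qquad\text{and}\qquad|B_{i+2}\cap U|\le2|B_i\cap U|.$$

Each condition fails for at most $\log_2n$ even values, so $i\le4\lambda-4$. Output the cluster $Q=B_{i+1}$ and make it the home of every vertex in $B_i\cap U$. Then remove $B_{i+2}$ from $U$ and delete $Q$ from $H'$. Distances inside $Q$ are at most $2(i+1)r\le8\lambda r$, which proves Property 2.

We maintain the invariant that, for each $v\in U$, no vertex of $ball(v,r)$ has been deleted in the current phase. Under this invariant, all shortest paths of weight at most $r$ from $v$ are present in $H'$. If $v\in B_i\cap U$, it follows that $ball(v,r)\subseteq Q$, which proves Property 1. If $v\in U\setminus B_{i+2}$, it follows that $ball(v,r)$ is disjoint from $Q$, so the invariant is preserved.

The clusters of one phase are disjoint. By the second condition, at least half of the vertices removed from $U$ receive a home. Hence there are at most $\lambda$ phases, which proves Property 3. By the first condition, constructing $Q$ takes $O(n|B_{i+2}|)=O(n|Q|)$ time, so each phase takes $O(n^2)$ time. $\square$
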